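\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\def\P{\mathbb{P}}\def\Q{\mathbb{Q}}\def\E{\mathbb{E}}
\def\fS{\mathfrak{S}}\def\fW{\mathfrak{W}}\def\fN{\mathfrak{N}}\def\fA{\mathfrak{A}}\def\fE{\mathfrak{E}}
\def\cS{\mathcal{S}}\def\cN{\mathcal{N}}\def\cD{\mathcal{D}}
\def\g{\gamma}\def\z{\zeta}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\Acc}{Acc}

\begin{document}
\title{The threshold for complete mappings of random subsets\\ of an abelian group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X,Y,Z$ be random $m$-subsets of an abelian group of order $n$, chosen subject to $\sum X+\sum Y=\sum Z$. We prove that if $(1+\epsilon)\sqrt{\frac12n\log n}\le m\le n/2$, then w.h.p.\ there is a bijection $\phi:X\to Y$ such that $x\mapsto x+\phi(x)$ is a bijection onto $Z$. The constant cannot be improved. In fact, w.h.p.\ the only obstruction is an element lying in no solution of $x+y=z$, and we find the limiting probability in the critical window.
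\end{abstract}

\section{Introduction}
It is known exactly which finite groups have a complete mapping. Paige \cite{P} settled the abelian case, Hall and Paige \cite{HP} conjectured the general answer, and Wilcox \cite{W}, Evans \cite{E} and Bray \cite{B} confirmed it. See \cite{EMM} for an asymptotic count. The same question for subsets of a group is much less well understood, and we study it for sparse random subsets.

Let $G$ be an abelian group of order $n$ and let $X,Y,Z\subseteq G$ have size $m$. A \emph{complete mapping} of $(X,Y,Z)$ is a bijection $\phi:X\to Y$ such that $x\mapsto x+\phi(x)$ is a bijection onto $Z$. It can exist only if $\sum X+\sum Y=\sum Z$. For symmetry we replace $Z$ by $-Z$. A complete mapping then becomes a perfect matching of the 3-partite hypergraph with classes $X,Y,Z$ whose edges are the solutions of $x+y+z=0$. Let $H_{G,m}$ denote this hypergraph when $(X,Y,Z)$ is chosen uniformly from the triples of $m$-sets with $\sum X+\sum Y+\sum Z=0$.

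The random Hall--Paige theorem of M\"uyesser and Pokrovskiy \cite{MP} shows that the sum condition suffices for all sets close to random sets of density at least $n^{-1/10^{105}}$. It holds in every finite group, and it has settled several old problems. Lu, Wang and Zhang \cite{LWZ} found the asymptotic density above which the sum condition suffices for arbitrary sets. This leaves open how small random sets can be. We answer this question for abelian groups.

\begin{theorem}\label{th1}
Let $G$ be an abelian group of order $n$, and suppose that $m\le n/2$ and $m\to\infty$. Then w.h.p.\ $H_{G,m}$ has an isolated vertex or a perfect matching. If $m^2/n=\log m+c_n$, then
\[
\lim_{n\to\infty}\P(H_{G,m}\text{ has a perfect matching})=
\begin{cases}0&c_n\to-\infty,\\ e^{-3e^{-c}}&c_n\to c,\\ 1&c_n\to\infty.\end{cases}
\]
\end{theorem}

So the threshold is $m\sim\sqrt{\frac12n\log n}$, whatever the structure of $G$. (Sets of density above $1/2$ lie well inside the range studied in \cite{MP}.) For hypergraphs with independent edges the corresponding question is Shamir's problem, solved by Johansson, Kahn and Vu \cite{JKV} and sharpened by Kahn \cite{K1,K2}. Those proofs delete random edges one at a time. In $H_{G,m}$ the randomness lies in the vertices, and the property is not monotone in $m$.

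Our proof uses absorption \cite{RRS}, but without small gadgets. An absorber will be a set of $\Theta(m)$ vertices with nearly the expected number of perfect matchings. We show that such a set can usually take in twelve random elements of sum zero and remain an absorber. The vertices that we need to absorb are not random, so we exchange them for random ones by means of a reserved matching.

Several ideas are borrowed. Lemma \ref{upper} is the entropy bound of Radhakrishnan \cite{R} and Luria \cite{L}. Lemma \ref{flat} is a local form of the principle, central to \cite{K1}, that a large number of perfect matchings forces them to be evenly spread. We combine the second moment with concentration as in \cite{F}, and compare with planted models as in \cite{AC}. Splitting a leftover set into small zero-sum sets comes from \cite{MP}. A thin reserve that serves most vertices, with the rest served from the bulk, is used for loose Hamilton cycles in \cite{FP}.

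Besides the inequalities of Chernoff, Hoeffding, Harris and McDiarmid, we quote two results. The first is a case of Haxell's theorem \cite{H}.
\begin{theorem}\label{hax}
Let $(\Gamma_i)_{i\in I}$ be a finite family of graphs. Suppose that for every nonempty $J\subseteq I$, no set of at most $3(|J|-1)$ vertices meets all edges of $\bigcup_{i\in J}\Gamma_i$. Then one can choose pairwise disjoint edges, one from each $\Gamma_i$.
\end{theorem}
The second is Janson's inequality \cite[Theorem 2.14]{JLR}.
\begin{theorem}\label{jan}
Let $N$ count the members of a family of sets that lie in a binomial random set. Let $\mu=\E N$, and let $\bar\Delta$ be the expected number of ordered pairs of intersecting (possibly equal) members that both lie in it. Then $\P(N\le\theta\mu)\le\exp\{-(1-\theta+\theta\log\theta)\mu^2/\bar\Delta\}$ for $0\le\theta\le1$.
\end{theorem}

\section{Proof of Theorem \ref{th1}}
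Put $D=m^2/n$. A \emph{labelled set} $B$ is a set of vertices, each with a class in $\{1,2,3\}$ and a label in $G$. We write $\sum B$ for the sum of the labels and $B+U$ for a disjoint union. The edges of $H(B)$ are the zero-sum triples with one vertex in each class, and $\Phi(B)$ is the number of perfect matchings of $H(B)$. Two vertices are \emph{adjacent} if some edge contains both. We call $B$ \emph{$b$-balanced} if it has $b$ vertices in each class, and then put $\Psi(B)=\Psi(b)=b!^2/n^b$. We call $B$ \emph{proper} if no label is repeated within a class. In that case two vertices lie in at most one edge.

Fix an $m$-balanced vertex set $V$. Under $\P_0$ its labels are independent and uniform. Let $\P_1$ be $\P_0$ conditioned on $V$ being proper, and let $\P$ be $\P_1$ conditioned on $\sum V=0$. Under $\P$, the hypergraph $H(V)$ is $H_{G,m}$.

Suppose $m=o(n)$ and fix $x\in V$. The condition $\sum V=0$ forces the label of $x$. Under $\P_1$ the forced label is already used in the class of $x$ with probability at most $m/(n-m)$, as we see by exposing a label from another class last. Hence $\P_1(\sum V=0)\sim1/n$, and every event $\fE$ not involving the label of $x$ satisfies
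\begin{equation}\label{drop}
\P(\fE)\le(1+o(1))\P_1(\fE),\qquad \P(\fE)=\P_1(\fE)+o(1).
\end{equation}
Most of our work concerns the range
\begin{equation}\label{range}
0.9\log m\le D\le125\log n,
\end{equation}
which we assume in Sections 2 and 3 unless we say otherwise. Here $D=\Theta(\log n)$, $m=n^{1/2+o(1)}$ and $\P_0(V\text{ proper})\ge e^{-2D}$, so
\begin{equation}\label{poly}
\P(\fE)\le n^{260}\,\P_0(\fE\text{ and $V$ proper})\quad\text{for every event }\fE.
\end{equation}
An event holds \emph{q.s.} if it fails with probability $n^{-\omega(1)}$. We put $\g=D^{-1/5}$ and call a set \emph{small} if it has at most $mD^{-1/6}$ vertices. There are $e^{o(m)}$ small subsets of $V$.

Fix an $r$-balanced set $R\subseteq V$ with $r=\lfloor m/100\rfloor$. Split $V\setminus R$ into balanced sets $A_1,\dots,A_{16}$ of nearly equal sizes. A balanced set $B\subseteq V$ is \emph{near} $A_j$ if $B\triangle A_j$ is small. Put $\lambda=n/r^2$ and $\Xi(S)=\sum_F\lambda^{|F|}$, summed over all matchings $F$ of $H(S)$.

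A label $g$ is \emph{weak} for class $i$ if fewer than $D/100$ pairs of vertices outside $R$, one from each of the other two classes, have sum $-g$. A vertex is weak if its label is weak for its class.

A \emph{12-tuple} is an ordered 4-balanced labelled set with sum zero, so there are $n^{11}$ of them. We say that $B$ \emph{accepts} the 12-tuple $U$ if $\Phi(B+U)\ge D^{-5}\Phi(B)>0$. We call $B$ \emph{receptive} if it accepts all but an $\eta$-fraction of the 12-tuples. The constant $\eta>0$ is chosen at the end of this section. We need four properties of the labels.
\begin{itemize}
\item[$\fS$:] All degrees are at most $CD$, and every $S\subseteq V$ contains at most $C|S|(1+D(|S|/m)^{1/3})$ adjacent pairs.
\item[$\fW$:] There are at most $m^{1/2}$ weak vertices. Each class has at most $n/10$ weak labels. No path of at most four edges joins two weak vertices.
\item[$\fN$:] $\Xi(R)\ge\exp(-mD^{-0.47})\E_0\Xi(R)$. Each $A_j$ has a balanced subset $B$, omitting $\lceil\g m\rceil$ vertices per class, with $\Phi(B)\ge\exp(-mD^{-0.19})\Psi(B)$.
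\item[$\fA$:] Every $B$ that is near some $A_j$ and has $\Phi(B)\ge\exp(-mD^{-1/6})\Psi(B)$ is receptive.
\end{itemize}
The next three lemmas are proved in Section \ref{props}.

\begin{lemma}\label{typical}
There is an absolute constant $C\ge1$ such that $\P(\fS\fN\fA)=1-O(n^{-20})$ for every fixed $\eta>0$. Also $\P(\fW)=1-o(1)$. If $D\ge30\log n$, then with probability $1-O(n^{-20})$ the property $\fW$ holds and no vertex is weak.
\end{lemma}

\begin{lemma}\label{iso}
In place of \eqref{range}, suppose that $m\to\infty$ and $D=O(\log m)$. Let $I$ be the number of isolated vertices of $H_{G,m}$. If $c_n\to c$, then $I$ is asymptotically Poisson with mean $3e^{-c}$. If $c_n\to\infty$ then $I=0$ w.h.p., and if $c_n\to-\infty$ then $I>0$ w.h.p.
\end{lemma}

\begin{lemma}\label{count}
Let $B$ be $b$-balanced with independent uniform labels, where $b=\Theta(m)$. Let $N_s$ be the number of $s$-edge matchings of $H(B)$, and let $\mu_s=\E N_s=(b)_s^3/(s!\,n^s)$. If $t\ge mD^{-1/2}\log D$ and $s\le b-t$, then $N_s\ge\mu_se^{-O(t\log D)}$ with probability $1-e^{-\Omega(t^2/m)}$.
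\end{lemma}

The aim of this section is the following statement.
\begin{theorem}\label{core}
In the range \eqref{range}, the probability that $\fW$ holds, no vertex is isolated and $\Phi(V)=0$ is $O(n^{-20})$.
\end{theorem}
Together with Lemmas \ref{typical} and \ref{iso}, this proves Theorem \ref{th1} for $D\le125\log n$. Larger $D$ are treated in Section \ref{large}. We begin with two short lemmas.

\begin{lemma}\label{deg}
Let $X',Y',Z'$ be disjoint sets of $\Theta(m)$ vertices with independent uniform labels. Let $\rho(g)$ count the pairs in $Y'\times Z'$ with sum $-g$, and let $\mu=|Y'||Z'|/n$. With probability $1-e^{-\Omega(\g^2m)}$:
\begin{enumerate}[(i)]
\item $\rho<\mu/2$ for only $O(\g n)$ labels and $O(\g m)$ vertices of $X'$;
\item $|\rho-\mu|>\sqrt\g D$ for only $O(\sqrt\g m)$ vertices of $X'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each $\rho(g)$ is a sum of pairwise independent indicators, so $\sum_g|\rho(g)-\mu|$ has mean at most $n\sqrt\mu=o(\g Dn)$. Changing one label changes this sum by $O(m)$. By McDiarmid's inequality it is at most $\g Dn$ with probability $1-e^{-\Omega(\g^2m)}$. This bounds the numbers of exceptional labels, and the Chernoff bound does the rest.
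\end{proof}

\begin{lemma}\label{private}
Assume $\fS$. For every $c>0$ there is $c'=c'(c,C)>0$ with the following property. Suppose that each $u\in W\subseteq V$ has a list of at least $cD$ edges containing $u$, and that $1\le\tau\le c'\min\{D,(m/|W|)^{1/4}\}$. Then we can choose $\tau$ edges $e$ from the list of each $u$ so that all the pairs $e\setminus\{u\}$ are disjoint.
\end{lemma}
\begin{proof}
Apply Theorem \ref{hax} to $\tau$ copies of each list of pairs. If its hypothesis fails, there are a nonempty $T\subseteq W$ and a set $S$ of at most $3\tau|T|$ vertices meeting every pair listed for a vertex of $T$. Then $T\cup S$ contains at least $cD|T|/2$ adjacent pairs. But $\fS$ allows at most $4C\tau|T|(1+D(4\tau|W|/m)^{1/3})\le4CD|T|(c'+2c'^{4/3})$, which is smaller for small $c'$.
\end{proof}

\paragraph{The reserve.}
Let $L$ consist of the weak vertices and their neighbours, and put $R'=R\setminus L$. Given the labels, choose a matching $F$ of $H(R')$ with probability $\lambda^{|F|}/\Xi(R')$. Split $F$ into 54 nearly equal parts by a fixed rule that ignores labels.

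Six of the parts are called $F_{p,i}$, for $p\in\{1,2\}$ and $i\in\{1,2,3\}$, and their members are \emph{option edges}. The class-$i$ vertex of an edge of $F_{p,i}$ is a \emph{$p$-anchor}, and its other two vertices are \emph{hidden}. A \emph{$p$-option} of a vertex $u$ is an edge consisting of $u$ and two $p$-anchors. A vertex outside the option edges is \emph{poor} if, for some $p$, it has fewer than $10^{-10}D$ $p$-options.

The other 48 parts consist of \emph{helper edges}, which we use to move sums around. Let $(f_1,f_2,f_3)$ be a triple of zero-sum elements of $G^3$. Its \emph{head} $T$ consists of the class-$i$ entry of $f_i$ for $i=1,2,3$. Its \emph{tail} $T^*$ consists of the other six entries, so $\sum T^*=-\sum T$. Let $\Omega_s$ be the set of the $n^5$ such triples with $\sum T=s$.

Suppose that $P_1,\dots,P_{16}$ are 1-balanced labelled sets with total sum zero, and that $s\in G$. Put $s_j=s-\sum(P_1+\dots+P_j)$ and $\Omega(P,s)=\Omega_{s_1}\times\dots\times\Omega_{s_{16}}$. A member of $\Omega(P,s)$ with heads $T_j$ and tails $T_j^*$ defines the 12-tuples
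\begin{equation}\label{Uj}
U_j=P_j+T_{j-1}^*+T_j\qquad(j\bmod16).
\end{equation}
Given $B_1,\dots,B_{16}$, let $\cS(B,P,s)$ be the set of members of $\Omega(P,s)$ for which $B_j$ accepts $U_j$ for every $j$. Call this set \emph{dense} if it contains at least half of $\Omega(P,s)$.

\begin{lemma}\label{reserve}
Q.s., either one of $\fS,\fW,\fN$ fails or the following all hold.
\begin{enumerate}[(a)]
\item $r/4\le|F|\le r/2$, and $H(R\setminus V(F))$ has a matching missing only $O(\g m)$ vertices.
\item There are $O(\g m)$ poor vertices.
\item Let $J$ be small, let each $B_j$ be near $A_j$, and let $\cS$ be either a set $\Omega_s^{16}$ or a dense set $\cS(B,P,s)$. Then some member of $\cS$ is formed by helper edges, one from each of the 48 parts, that avoid $J$ and all the $B_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Q$ be the law on pairs (labels, $F$) given by
\[
\Q(\text{labels},F)=\P_0(\text{labels})\,\lambda^{|F|}\,\mathbf 1\{F\text{ is a matching of }H(R)\}/\E_0\Xi(R).
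\]
On $\fS\fW$ we have $\Xi(R)\le\Xi(R')(1+\lambda CD)^{|L|}$ and $|L|=O(m^{1/2}D)$. So by \eqref{poly}, on $\fS\fW\fN$ the true law is at most $\exp(mD^{-0.45})$ times $\Q$. As $\g^2=D^{-0.4}$, it suffices to show that (a)--(c) fail with $\Q$-probability $e^{-\Omega(\g^2m)}$.

Under $\Q$, the probability that $|F|=s$ is proportional to $\lambda^s\mu_s$, where $\mu_s$ is as in Lemma \ref{count} with $b=r$. The ratio of consecutive terms is
\begin{equation}\label{ratio}
\lambda\mu_{s+1}/\mu_s=(r-s)^3/(r^2(s+1)).
\end{equation}
This exceeds $1.1$ for $s\le0.3r$ and is below $0.6$ for $s\ge0.4r$, which gives the bounds on $|F|$. Now fix such an $F$. Its edges carry independent uniform zero-sum triples, and all other labels are independent and uniform. Lemma \ref{count} with $t=\lceil\g m\rceil$ completes (a). Each part has at least $m/22000$ edges, so Lemma \ref{deg}(i) gives (b).

For (c), there are $e^{o(m)}$ choices of $J$, the vertex sets $B_j$, $P$ and $s$. Fix one, and condition on all labels except those of the helper edges avoiding $J$ and the $B_j$. This determines $\cS$, and leaves $\Theta(m)$ independent uniform edges in each part. Take a Poisson number of them, with mean half the number available. Except with probability $e^{-\Omega(m)}$, each part then contains a binomial random set of zero-sum triples of density $q=\Theta(m/n^2)$.

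In Theorem \ref{jan} we have $\mu=\Theta((q^3n^5)^{16})$. Let $K$ be a nonempty set of the 48 positions. The projection onto $K$ of the full product of the sets $\Omega_{s_j}$ has fibres of equal size. The expected number $\mu_K$ of projections present is, up to constants, a product of factors $qn^2$, $q^2n^4$ and $q^3n^5$, each of which is $\Omega(m)$. Hence $\bar\Delta=O(\sum_K\mu^2/\mu_K)=O(\mu^2/m)$. So no member of $\cS$ is present with probability $e^{-\Omega(m)}$, and we take a union bound.
\end{proof}

Let $\cD$ be the following data: $F$, the labels of all vertices that are not hidden, the set of weak vertices, and the edges containing weak vertices. Given $\cD$, either hidden label of an option edge determines the other. Call the one in the lower class the \emph{value} of the edge.

\begin{lemma}\label{fresh}
Suppose that $\cD$ satisfies the first two conditions of $\fW$. Conditional on $\cD$ and on the values of all other option edges, an option edge $f$ takes any given value with probability at most $200/n$.
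\end{lemma}
\begin{proof}
Changing the value of $f$ preserves $\sum V$. It also preserves the weak labels, since $f\subseteq R$. Let $\Lambda$ be the set of values consistent with the conditioning. A value lies in $\Lambda$ provided that both hidden labels are unused in their classes, are not weak, and lie in no edge with a weak vertex. An edge containing both hidden vertices must be $f$. So at most $2m+n/5+2m^{3/2}$ values are excluded, and $|\Lambda|\ge n/2$.

The set $R'$ is determined by $\cD$. A value $g\in\Lambda$ therefore has conditional probability proportional to $1/\Xi_g$, where $\Xi_g$ is $\Xi(R')$ computed with this value. Let $\Xi^-$ be the value of $\Xi$ on $R'$ minus the two hidden vertices, and let $d_g,d_g'$ be their degrees in $H(R')$. Then
\[
\Xi^-\le\Xi_g\le\Xi^-(1+\lambda d_g)(1+\lambda d_g').
\]
A pair of other vertices forms an edge with a given hidden vertex for at most one $g$. Hence $\sum_{g\in\Lambda}\lambda(d_g+d_g')\le2\lambda(r^2+n)\le3n$. At least $n/4$ values $g\in\Lambda$ thus have $\lambda(d_g+d'_g)\le12$, and so $\Xi_g\le49\,\Xi^-$. Every conditional probability is therefore at most $196/n$.
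\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
We give a procedure that starts from $\cD$ and reveals values of option edges as it goes. It always makes the first valid choice in a fixed order, so its decisions depend only on what has been revealed. It \emph{halts} if one of the first two conditions of $\fW$ fails, if an object it asks for does not exist, or if one of its sets $B_j$ is not receptive. As we describe it, we check that it does not halt when $\fS\fW\fN\fA$ and (a)--(c) hold and no vertex is isolated.

\emph{Step 1: weak and poor vertices.} Choose an edge at each weak vertex. These edges lie in $L$, so they avoid $F$, and they are disjoint by $\fW$. Let $W'$ be the set of poor vertices outside these edges and outside $F$. Each $u\in W'$ lies in at least $D/100$ edges whose other two vertices are outside $R$. By the path condition in $\fW$, at most three of these meet an edge already chosen, and we discard those.

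By (b) and $\fS$, every subset $S$ of $W'$ contains $o(D|S|)$ adjacent pairs. So we can order $W'$ so that each vertex has $o(D)$ earlier neighbours. Discard also the edges at $u$ that contain an earlier vertex. Lemma \ref{private} with $\tau=1$ now gives edges $e_u$ such that the pairs $e_u\setminus\{u\}$ are disjoint. Go through $W'$ in order, and take $e_u$ unless $u$ is already covered. We obtain a matching $M$ with $O(\g m)$ edges, disjoint from $F$, that covers all weak vertices and all poor vertices outside $F$.

\emph{Step 2: the bulk.} Take the sets $B_j\subseteq A_j$ given by $\fN$. From each perfect matching of $B_j$, delete the edges meeting $V(M)$. There are $e^{O(\g m\log D)}$ possibilities for the deleted set, and we remove from $B_j$ the vertices of the most frequent one. Since $\Psi(b+1)/\Psi(b)=\Theta(D)$ for $b=\Theta(m)$, we have
\begin{equation}\label{inv}
|B_j\triangle A_j|=O(\g m),\qquad \Phi(B_j)\ge\exp\{-mD^{-0.19}-O(\g m\log D)\}\Psi(B_j).
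\end{equation}
By $\fA$, any set satisfying \eqref{inv} is receptive. Next, add to $M$ those edges of the matching in (a) that avoid $V(M)$.

Let $W_0$ be the set of vertices not in $M$, $F$ or any $B_j$. It is balanced, has $O(\g m)$ vertices and contains no poor vertex. Its sum is zero, because $\sum V=0$ and its complement has a perfect matching.

\emph{Step 3: zero-sum groups.} Split $W_0$ into 1-balanced sets $W_1,\dots,W_k$. Using (b) and (c) repeatedly, choose $k$ disjoint triples of helper edges, containing no poor vertex, whose heads satisfy $\sum T_i=-\sum(W_1+\dots+W_i)$. Remove these edges from $F$. The \emph{groups} $W_i+T_{i-1}^*+T_i$, for $i\bmod k$, are 4-balanced and have sum zero. It remains to cover the $O(\g m)$ groups.

\emph{Step 4: absorption.} There are two phases. In phase $p$ we use Lemma \ref{private} to give each vertex of each uncovered group a sequence of $\tau_p$ $p$-options, with no anchor used twice. We then treat the groups in turn, making \emph{attempts} on each until one succeeds or $\tau_p$ have failed.

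The $t$th attempt on a group uses the $t$th options of its twelve vertices. These contain 24 anchors, eight in each class. Reveal the values of the 24 option edges containing them. The 48 hidden labels have sum zero, because the group does. Arrange the 24 edges in eight triples $(f,f',f'')$ with anchors in classes $1,2,3$ respectively. From each triple form two 1-balanced sets of hidden vertices, taking classes $1,2,3$ from $(f',f'',f)$ for one and from $(f'',f,f')$ for the other. This gives sets $P_1,\dots,P_{16}$, each drawn from three different option edges.

The attempt \emph{succeeds} if $\cS(B,P,s)$ is dense for some $s$. In that case we use (c) to form a member of this set from helper edges still in $F$. We add the twelve options to $M$ and remove the 24 option edges and 48 helper edges from $F$. We also replace each $B_j$ by $B_j+U_j$, with $U_j$ as in \eqref{Uj}. The group is now covered, and so is every vertex removed from $F$. There are $O(\g m)$ successes, and each divides $\Phi(B_j)$ by at most $D^5$, so \eqref{inv} persists. If every group gets covered, then $M$, the rest of $F$ and perfect matchings of the $B_j$ form a perfect matching of $H(V)$.

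We now bound the probability that an attempt fails. Suppose first that the 24 values are independent and uniform. Choose $s$ uniformly, and then a uniform member of $\Omega(P,s)$. Each $P_j$ is uniform in $G^3$. Given $P$, the sum $s_{j-1}$ is uniform, so $T_{j-1}^*$ is uniform in $G^6$. Given these, $T_j$ is uniform subject to $\sum U_j=0$. So each $U_j$ is a uniform 12-tuple. As the $B_j$ are receptive, some $U_j$ is not accepted with probability at most $16\eta$. By Markov's inequality, the attempt fails with probability at most $32\eta$.

By Lemma \ref{fresh}, the true probability of failure, conditional on everything revealed before the attempt, is therefore at most $\theta=32\cdot200^{24}\eta$.

Let $c'$ be given by Lemma \ref{private} for $c=10^{-10}$. It does not depend on $\eta$. In phase 1 there are $O(\g m)$ vertices to cover, so we may take $\tau_1=\lfloor D^{1/25}\rfloor$. If $\theta\le1/2$, the number of groups that fail all their attempts is dominated by $\Bin(m,D^{-5})$, and q.s.\ they contain at most $m/D^4$ vertices. In phase 2 we may then take $\tau_2=\lfloor c'D\rfloor$. Some group fails all its attempts in this phase with probability at most $m\theta^{\tau_2}$. This is $O(n^{-20})$ once $\eta$ is a sufficiently small constant. Lemmas \ref{typical} and \ref{reserve} complete the proof.
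\end{proof}

\section{Counting and absorbing in sparse random sets}\label{props}
Here we prove Lemmas \ref{typical}, \ref{iso} and \ref{count}, taking the four properties in turn. The main point is $\fA$.

\subsection{Property $\fS$}
By \eqref{poly}, it suffices to show that under $\P_0$ the set $V$ is proper and violates $\fS$ with probability $O(n^{-280})$. Given two proper classes, a vertex of the third class has degree equal to the size of the intersection of one class with a translate of the negative of the other. Exposing the labels of one of the two classes last, this is dominated by $\Bin(m,m/n)$.

Next, fix $g\ne0$ and expose the labels of one class in turn. On proper outcomes, each label creates at most two ordered pairs with difference $g$, and it creates one or more with probability at most $2m/n$. So for a large constant $C_1$ we may assume that all degrees are at most $C_1D$, and that each $g\neq0$ is a difference within a class at most $C_1D$ times.

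Let $C_2\ge1000$ be a large constant. If the bound on adjacent pairs fails with $C=6C_2$, then the adjacency graph between some two classes has a subgraph with $s$ vertices and minimum degree at least $\delta=\lceil C_2(1+D(s/m)^{1/3})\rceil$. Select each vertex on its smaller side with probability $10/\delta$. Each vertex on the other side has at least two selected neighbours with probability at least $0.99$. By Markov's inequality, there is a set $T$ of $t=\lfloor10s/\delta\rfloor$ vertices in one class such that at least $s/4$ vertices of another class have two neighbours in $T$.

Fix $T$, and condition on the labels of its class and of the third class. The difference bound shows that at most $C_1Dt^2$ labels give a vertex two neighbours in $T$. So the number of such vertices is binomial with mean at most
\[
C_1D^2t^2/m\le100C_1C_2^{-2}s(s/m)^{1/3}.
\]
For large $C_2$, it reaches $s/4$ with probability at most $(s/100m)^{s/12}$. There are at most $(200em/s)^{s/100}$ choices of $T$. The total failure probability is $O\big(\sum_{C_2\le s\le2m}(s/100m)^{s/15}\big)$, which is $O(n^{-280})$ for large $C_2$.

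\subsection{Property $\fW$ and isolated vertices}
Here we assume only that $m\to\infty$ and $D=O(\log m)$. Work under $\P_1$, and condition on the labels of $O(1)$ vertices, including $k$ specified ones. Except with probability $e^{-\Omega(m^{1/3})}$, the remaining labels in each class lie between two binomial random sets of densities $p=(1\pm m^{-1/3})m/n$.

In the binomial model, count the pairs of labels that form an edge with a specified vertex. We have $\mu=kD+o(1)$ and $\bar\Delta=\mu+O(np^3)=\mu+o(1)$. Theorem \ref{jan} and Harris' inequality give
\begin{equation}\label{isoprob}
\P_1(\text{the $k$ vertices are isolated})\sim e^{-kD}.
\end{equation}
The upper bound here holds for any conditioned labels. For the lower bound we condition only on the $k$ labels, which contain an edge with probability $o(1)$.

If we count only pairs outside $R$, then $\mu\ge0.98kD$ for large $n$. Theorem \ref{jan} with $\theta=0.011$ shows that in the range \eqref{range},
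\begin{equation}\label{weakprob}
\P_1(\text{the $k$ vertices are weak}\mid\text{the conditioned labels})\le e^{-0.9kD}.
\end{equation}

We transfer \eqref{weakprob} to $\P$ using \eqref{drop}, with $x\in R$ chosen outside the conditioned vertices. The expected number of weak vertices is $O(me^{-0.9D})$. This is $o(m^{1/2})$, and it is $O(n^{-20})$ if $D\ge30\log n$. The expected number of shortest paths with at most four edges between two weak vertices is $O(mD^4e^{-1.8D})=o(1)$. The bound on weak labels holds q.s.\ by Lemma \ref{deg}(i) and \eqref{poly}. This proves the claims about $\fW$ in Lemma \ref{typical}.

\begin{proof}[Proof of Lemma \ref{iso}]
Fix $x$ in class 1. The estimate \eqref{isoprob} applies equally to $H(V-x)$. So under $\P_1$, the number of its isolated vertices has $k$th factorial moment $\sim(3me^{-D})^k$. If $c_n\to-\infty$, the same calculation for class 1 and Chebyshev's inequality give an isolated vertex in class 1 w.h.p., and it stays isolated when $x$ is restored. If $c_n\to c$ we get the Poisson limit, and if $c_n\to\infty$ there is w.h.p.\ no isolated vertex.

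By \eqref{drop}, these conclusions hold under $\P$. In the last two cases $D\to\infty$. Apply \eqref{drop} again, dropping a different vertex. It shows that $x$ is isolated with probability $O(e^{-D})$, and that $x$ is adjacent to an isolated vertex of $H(V-x)$ with probability $O(De^{-D})$. So w.h.p.\ restoring $x$ does not change the count.
\end{proof}

\subsection{Property $\fN$}
\begin{proof}[Proof of Lemma \ref{count}]
Let $M,M'$ be matchings of the complete 3-partite hypergraph on $B$. Call a component of $M\cup M'$ \emph{closed} if both matchings cover all of it, and let $c(M,M')$ be the number of closed components. We claim that
\begin{equation}\label{two}
\P_0(M\cup M'\subseteq H(B))=n^{-|M|-|M'|+c(M,M')}.
\end{equation}
Take a spanning tree on the edges of each component, two edges being joined by a vertex they share. If the component is not closed, root the tree at an edge with a vertex that is covered only once. Working towards the root, each equation determines the label of the vertex joining its edge to the parent. The equation of the root determines one more label, unless the component is closed, in which case it follows from the others. This proves \eqref{two}.

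Thus $\E N_s^2=\mu_s^2\,\E n^{c(M,M')}$ for independent uniform $s$-edge matchings $M,M'$. Extending them to uniform perfect matchings cannot decrease $c$. A fixed partition of a perfect matching $M$ into blocks of sizes $k_1,\dots,k_j$ is respected by $M'$ with probability $(\prod k_i!/b!)^2$. Therefore
\[
\E n^{c}\le\sum_{j\ge1}\frac{n^j}{j!}\sum_{\substack{k_1+\dots+k_j=b\\ k_i\ge1}}\frac{\prod k_i!}{b!}
\le\sum_{j=1}^b\frac{(4n)^j}{j!}\,\frac{(b-j+1)!}{b!}\le b\,e^{4en/b}=e^{O(m/D)}.
\]
The second inequality follows by induction from $\sum_{k=1}^{N-1}k!(N-k)!\le4(N-1)!$. The third uses $(b)_j\ge(b/e)^j$.

Call a labelling \emph{rich} if $N_{s+t}\ge\mu_{s+t}/4$ and there are at most $C_3mD$ edges. By \eqref{two}, conditional on the presence of a fixed matching, the expected number of edges is $O(mD)$. So for a large constant $C_3$ we have $\E(N_{s+t}\mathbf 1_{\rm rich})\ge\mu_{s+t}/4$. By the Cauchy--Schwarz inequality, a labelling is rich with probability $e^{-O(m/D)}$.

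Apply McDiarmid's inequality to the Hamming distance from the set of rich labellings. The lower tail shows that its mean is $O(m/\sqrt D)=o(t)$. The upper tail then shows that it is at most $t$ with probability $1-e^{-\Omega(t^2/m)}$.

In that case, each $(s+t)$-edge matching of a nearest rich labelling contains an $s$-edge matching of $H(B)$. Each of the latter arises at most $\binom{C_3mD}{t}=e^{O(t\log D)}$ times. Finally, $\mu_{s+t}/\mu_s\ge(t^3/e^3bn)^t\ge e^{-O(t\log D)}$.
\end{proof}

Apply Lemma \ref{count} to $R$, with $t=\lceil mD^{-1/2}\log D\rceil$ and with $s$ maximising $\lambda^s\mu_s$. By \eqref{ratio}, $s\le r/2$. Since $\Xi(R)\ge\lambda^sN_s$ and $\E_0\Xi(R)\le(r+1)\lambda^s\mu_s$, we get the first part of $\fN$.

Next apply it to $A_j$, which is $b$-balanced say, with $t=\lceil\g m\rceil$ and $s=b-t$. Here $\mu_s=\binom bt^3\Psi(s)$. Averaging over the $\binom bt^3$ possible covered sets gives the second part. By \eqref{poly}, $\fN$ holds q.s.

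\subsection{Property $\fA$}
Let $m/20\le b\le m$ and put $d=b^2/n$. Call a $b$-balanced labelled set \emph{tame} if it is proper, satisfies the two bounds in $\fS$, and all but $mD^{-1/20}$ of its vertices have degree within $D^{19/20}$ of $d$. The estimates below are uniform over tame sets.

\begin{lemma}\label{upper}
Let $B$ be tame and let $B'\subseteq B$ be $(b-j)$-balanced, where $j\le\beta b$ and $\beta\le1/10$ is fixed. Then $\Phi(B')\le\Psi(b)\,d^{-j}\exp\{O(\beta^{4/3}b)+o(b)\}$.
\end{lemma}
\begin{proof}
The number of edges meeting $B\setminus B'$ is at least the sum of the degrees in that set, minus its number of adjacent pairs. So $H(B')$ has at most $bd-3jd+(O(\beta^{4/3})+o(1))bd$ edges. Its average degree is thus at most $d'=d\exp\{-2j/b+O(\beta^{4/3})+o(1)\}$.

Take a uniform perfect matching of $B'$. Give the class-1 vertices independent uniform times in $[0,1]$, and reveal their matching edges in decreasing order of time. Fix the matching and the time $t$ of $x$. Any other edge at $x$ meets two further matching edges, so it is still available when we reach $x$ with probability $t^2$. The chain rule for entropy and Jensen's inequality give
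\[
\log\Phi(B')\le\sum_x\int_0^1\log(1+\deg(x)t^2)\,dt\le(b-j)(\log d'-2+o(1)).
\]
Now substitute for $d'$, and use $\log\Psi(b)=b(\log d-2)+o(b)$.
\end{proof}

Let $B'\subseteq B$ be balanced and let $f=\{v_1,v_2,v_3\}$ be an edge of $H(B')$. A \emph{star} at $f$ is a triple of disjoint edges $e_1,e_2,e_3$ of $H(B')$ with $e_i\cap f=\{v_i\}$. Its six vertices outside $f$ are its \emph{tips}. It is a \emph{claw} if tips from different $e_i$ are never adjacent. A claw is \emph{fair} if
\[
\Phi(B'-e_1-e_2-e_3)\ge d^{-4}\Phi(B').
\]
Given $\z>0$, we call $f$ \emph{flexible} in $B'$ if there are at least $(1-\z)d^3$ fair claws at $f$.

\begin{lemma}\label{flat}
For every $\z\in(0,1/10)$ there is $\alpha>0$ such that the following holds for large $n$. Let $B$ be tame, and let $B'\subseteq B$ be $(b-j)$-balanced with $j\le\alpha b$ and $\Phi(B')\ge e^{-\alpha b}d^{-j}\Psi(b)$. Then every perfect matching $M$ of $B'$ has at most $\z b$ edges that are not flexible.
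\end{lemma}
\begin{proof}
Choose $\beta$ small in terms of $\z$, put $\alpha=\z\beta/8$, and suppose that $M$ is a counterexample. Then there is a set $M_1\subseteq M$ of at least $\z b/2$ edges that are not flexible and whose vertices have degree at most $(1+o(1))d$. The $O(D)$ neighbours of an edge $f$ contain $O(D)$ adjacent pairs, by $\fS$. So only $O(D^2)$ stars at $f$ are not claws.

Let $M'$ be a uniform perfect matching of $B'$. It contains a given unfair claw with probability less than $d^{-4}$. So with probability at least $1/2$, it contains unfair claws at only $o(b)$ edges of $M_1$.

Let $S$ be a uniform subset of $M_1$ of size $k=\lceil\beta b\rceil$. Call $f\in S$ \emph{crowded} if some edge of $M'$ meets both $f$ and another member of $S$. For fixed $M'$, the expected number of crowded edges is at most $6k^2/|M_1|=O(\beta/\z)k$. We can therefore fix $S$ so that at least a quarter of all $M'$ have $o(b)$ unfair claws at edges of $S$ and at most $k/4$ crowded edges. Call these $M'$ \emph{usual}.

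Let $\cN$ be the set of edges of $M'$ that meet $V(S)$. We build $\cN$ by going through $S$ in order, and give each new edge the weight $1/d$. If a vertex of $f\in S$ is already covered when we reach it, then $f$ is crowded, and the ways of covering its other vertices have total weight at most $1+o(1)$. Otherwise we add either $f$ itself or a star at $f$. The unfair claws have total weight at most $1+o(1)$. All the other choices together have weight at most $1-\z+o(1)$.

In this second case, multiply the weight of each unfair claw by $\z/4$, and that of each other choice by $(1-\z/2)^{-1}$. The total weight of the step is then at most 1. For a usual $M'$, the product of these multipliers is at least $(1-\z/2)^{-3k/4}e^{-o(b)}\ge e^{\z k/4}$. Summing over the sets $\cN$ that arise from usual $M'$, we obtain
\[
\sum_{\cN}d^{-|\cN|}\le e^{-\z k/4+o(b)}.
\]
Since $j+|\cN|\le5\beta b$, Lemma \ref{upper} bounds the number of ways to complete each $\cN$. Hence
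\[
\tfrac14\Phi(B')\le\Psi(b)\,d^{-j}\exp\{-\z\beta b/4+O(\beta^{4/3}b)+o(b)\}.
\]
For small $\beta$, this contradicts the lower bound on $\Phi(B')$.
\end{proof}

\begin{lemma}\label{absorb}
For every $\eta\in(0,1)$ there is $\delta>0$ such that the following holds for large $n$. Let $B$ be $b$-balanced with independent uniform labels. The probability that $B$ is tame, has $\Phi(B)\ge e^{-\delta b}\Psi(b)$, and is not receptive is at most $e^{-\delta b}$.
\end{lemma}
\begin{proof}
Choose $\z$ small in terms of $\eta$, and take $\alpha$ from Lemma \ref{flat}. Choose $\kappa$ small in terms of $\alpha$ and $\z$, and put $\delta=\eta\kappa/10$ and $k=\lfloor\kappa b\rfloor$. Call a labelling \emph{exceptional} if it has the three properties in the statement. We show that an exceptional set can be taken apart in a way that is very unlikely for random labels.

Fix an exceptional $B$ and a uniform perfect matching $M$ of it. Put $B_0=B$. For $i=1,\dots,k$, choose a uniform class-1 vertex of $B_{i-1}$, and let $f$ be the edge of $M$ containing it.
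\begin{itemize}
\item If $f$ is not flexible in $B_{i-1}$, put $B_i=B_{i-1}-f$. This is a \emph{short} step.
\item Otherwise, choose a uniform fair claw $(e_1,e_2,e_3)$ at $f$. Obtain $B_i$ by deleting $f$ and the edges of $M$ at the six tips. This is a \emph{long} step.
\end{itemize}
In a long step the seven deleted edges are distinct, by the definition of a claw. Their twelve vertices outside the claw form a 12-tuple $U_i$, and $B_i+U_i=B_{i-1}-e_1-e_2-e_3$. For a labelled set $B'$, put
\[
\Acc(B')=\{U:\ \Phi(B'+U)\ge d^{-4}\Phi(B')\}.
\]
The claw is fair and $\Phi(B_{i-1})\ge\Phi(B_i)$, so $U_i\in\Acc(B_i)$ in every long step.

Given the first $i$ steps, the rest of $M$ is a uniform perfect matching of $B_i$. So an outcome $\sigma$ of the next step has probability $\pi(\sigma)\Phi(B_{i+1})/\Phi(B_i)$, where $\pi(\sigma)$ is the probability of its choices of vertex and claw. We claim that w.h.p.:
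\begin{enumerate}[(i)]
\item for every $i$, the set $\Acc(B_i)$ has density at most $1-\eta/2$ among all 12-tuples;
\item at most $3\z k$ steps are short.
\end{enumerate}

For (i), fix a 12-tuple $U$. Run step $i+1$ on any perfect matching of $B_i+U$ in place of $M$. Use the same rules, computed in $B_i$, and stop if a matching edge containing a vertex of $U$ is met. For each matching the outcomes have total probability at most 1. Summing over the matchings gives
\[
\sum_\sigma\pi(\sigma)\,\Phi(B_{i+1}+U)\le\Phi(B_i+U).
\]
Hence $\Phi(B_i+U)/\Phi(B_i)$ is a nonnegative supermartingale. If $B$ does not accept $U$, it starts below $D^{-5}$, and so it ever reaches $d^{-4}$ with probability at most $1/D$. Such $U$ have density more than $\eta$, and (i) follows from Markov's inequality.

For (ii), let $j_i\le7k$ be the number of edges deleted in the first $i$ steps, and put $Y_i=d^{-j_i}\Phi(B)/\Phi(B_i)$. There are at most $CD$ possibilities for each edge of $M$ that a step inspects. So the conditional mean of $Y_{i+1}/Y_i$ is at most $(CD/d)^7\le C_4$, where $C_4=(400C)^7$. Thus w.h.p.\ $Y_i\le(2C_4)^k$ for all $i$. For small $\kappa$, this bound implies that $B_i$ satisfies the hypotheses of Lemma \ref{flat}. While it holds, each step is short with conditional probability at most $2\z$, and (ii) follows.

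Call the record $\sigma$ of all $k$ steps \emph{successful} if (i) and (ii) hold. If it has $\ell$ long steps, then its probability is
\[
\pi(\sigma)\frac{\Phi(B_k)}{\Phi(B)}\le w_\ell\,\frac{e^{\delta b}\,\Phi(B_k)}{\Psi(b)},\qquad w_\ell=(b-7k)^{-k}\big((1-\z)d^3\big)^{-\ell}.
\]
Here $\pi(\sigma)$ is the product over the steps. Consequently, for every labelling,
\begin{equation}\label{encode}
\mathbf 1\{B\text{ exceptional}\}\le\frac{2e^{\delta b}}{\Psi(b)}\sum_{\sigma\text{ successful}}w_\ell\,\Phi(B_k).
\end{equation}

We now take expectations over the labels. Regard $\sigma$ as a list of vertices. There are at most $b^3$ choices for a short step and $b^{21}$ for a long step. Fix the list, and expose first the labels of $B_k$, and then those deleted in steps $k,k-1,\dots,1$. We have $\E\Phi(B_k)=\Psi(b-j)$, where $j=k+6\ell$. The edge of a short step is present with probability $1/n$.

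Consider the ten equations of a long step. The labels of $U_i$ determine those of the tips, and these determine the labels of $f$. The equation for $f$ then says that $\sum U_i=0$. So the ten edges are present with probability $n^{-10}$. Given this, $U_i$ is a uniform 12-tuple, independent of $B_i$. Success requires that $U_i\in\Acc(B_i)$ and that $\Acc(B_i)$ has density at most $1-\eta/2$. The step therefore contributes a factor of at most $(1-\eta/2)n^{-10}$.

Now $b^3/n=bd$, $b^{21}/n^{10}=bd^{10}$ and $\Psi(b-j)/\Psi(b)\le d^{-j}(1-7\kappa)^{-2j}$. The powers of $b$ and $d$ cancel, and \eqref{encode} gives
\[
\P_0(B\text{ exceptional})\le2e^{\delta b+O(\kappa k)}\sum_{\ell\ge(1-3\z)k}\binom k\ell\left(\frac{1-\eta/2}{1-\z}\right)^\ell\le2e^{\delta b-\eta k/4}\le e^{-\delta b},
\]
provided that $\z$ and $\kappa$ are small.
\end{proof}

We can now verify $\fA$. By Lemma \ref{deg}(ii) and \eqref{poly}, q.s.\ all but $O(\sqrt\g m)$ vertices of each $A_j$ have degree in $H(A_j)$ within $\sqrt\g D$ of the mean. On $\fS$, passing to a set near $A_j$ changes the degrees by a total of $O(mD^{5/6})$, and changes $d$ by $O(D^{5/6})$. So every set near $A_j$ is tame. There are $e^{o(m)}$ such sets. By Lemma \ref{absorb} and \eqref{poly}, q.s.\ none of them is exceptional. Thus q.s.\ either $\fS$ fails or $\fA$ holds, and Lemma \ref{typical} is proved.

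\section{Dealing with large sets}\label{large}
Suppose now that $D>125\log n$ and $m\le n/2$. In the absence of monotonicity, we reduce to the range \eqref{range} by repeated halving.

Call $S\subseteq G$ \emph{unbiased} if $|\sum_{g\in S}\chi(g)|\le|S|/2$ for every nontrivial character $\chi$. Let $S$ be unbiased, let $\sqrt n\le k\le2|S|/3$, and let $K$ be a uniform $k$-subset of $S$. We claim that
\begin{equation}\label{equi}
\P\Big(\sum K=g\Big)\sim1/n\quad\text{uniformly in }g\in G.
\end{equation}
Put $p=k/|S|$, so that $\P(\Bin(|S|,p)=k)\ge1/(|S|+1)$. For nontrivial $\chi$, extracting the coefficient of $z^k$ gives
\[
\Big|\E\chi\Big(\sum K\Big)\Big|\le(|S|+1)\max_{|z|=1}\prod_{g\in S}|1-p+pz\chi(g)|\le(|S|+1)e^{-p(1-p)|S|/2}.
\]
This is $o(1/n)$, and \eqref{equi} follows by Fourier inversion.

Let $q(m)=\P_1(\sum V=0\text{ and }\Phi(V)=0)$. If $30\log n\le D\le125\log n$, then $q(m)=O(n^{-20})$ by Theorem \ref{core} and Lemma \ref{typical}, since an isolated vertex is weak.

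For larger $D$, split $V$ at random into balanced sets $V',V''$ with $m_1=\lfloor m/2\rfloor$ and $m_2=\lceil m/2\rceil$ vertices per class. By Hoeffding's inequality, the labels of class 1 q.s.\ form an unbiased set. If they do, then by \eqref{equi} the split has $\sum V'=0$ with probability at least $1/(2n)$. If also $\sum V=0$ and $\Phi(V)=0$, then both halves have sum zero and one of them has no perfect matching.

Given the labels of either half, the class-1 labels of the other half form a uniform subset of the unused labels. The unused labels form an unbiased set, as at most $n/4+1$ labels have been used. So the other half has sum zero with probability at most $2/n$. Therefore
\[
q(m)\le n^{-\omega(1)}+4\big(q(m_1)+q(m_2)\big).
\]
At most $\frac12\log_2n$ halvings bring $D$ into $[30\log n,125\log n]$. Hence $q(m)=O(n^{3/2}\cdot n^{-20})$. Finally, $\P_1(\sum V=0)\sim1/n$ by \eqref{equi} with $S=G$. So $H_{G,m}$ has a perfect matching w.h.p., and the proof of Theorem \ref{th1} is complete.\qed

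\section{Final remarks}
The theorem of \cite{MP} covers non-abelian groups as well, with the sum condition taken in the abelianisation. We expect Theorem \ref{th1} to hold there too. Our proof uses commutativity throughout, and an extension of Lemma \ref{absorb} would have to absorb tuples whose product is an arbitrary element of the commutator subgroup.

The argument is also non-constructive, since the absorbers come from the second moment method. We do not know whether a complete mapping can be found in polynomial time near the threshold.

\end{document}
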